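# The minimalist conjecture for the curves $y^2=x^3+D$ ordered by conductor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karighattam proved that $y^2=x^3\pm D$ have ranks $1$ and $0$, in an explicit order, for certain quotients $D$ of squarefree integers, provided $\mathbb Q(\sqrt[3]D)$ has odd class number. We remove both the class number and the squarefreeness hypotheses for 100% of $D$, ordered by conductor. More generally, half of all CM elliptic curves over $\mathbb Q$, ordered by conductor, have rank $0$ and half have rank $1$. The new input is that the $3^\infty$-Selmer corank is at most $1$ for almost all cubic twists, uniformly in the base curve.

## 1. Introduction

For $D\in\mathbb Q^\times$ let $E_D$ be the curve $y^2=x^3+D$. Karighattam [Ka, Theorem 1.1] proved the following.

> Let $D=a/b$ with $a,b$ squarefree, with $6,a,b$ pairwise coprime, and with $|D|\equiv5$ or $7\pmod 9$. Put $\epsilon=(-1)^{(a-b)/2}$. If $\mathbb Q(\sqrt[3]D)$ has odd class number, then $E_{\epsilon D}$ has rank $1$ and $E_{-\epsilon D}$ has rank $0$.

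### Previously known results

Let $\rho(D)$ be the $\mathbb Z_3$-corank of $\mathrm{Sel}_{3^\infty}(E_D/\mathbb Q)$. It is an upper bound for the rank, and $(-1)^{\rho(D)}$ is the root number [DD].

**Converse theorem.** *If $\rho(D)\le1$, then $\operatorname{ord}_{s=1}L(E_D,s)=\rho(D)$. By Gross–Zagier and Kolyvagin, $E_D$ then has rank $\rho(D)$ and finite Tate–Shafarevich group.*

Corank $0$ is due to Burungale and Tian [BT], and corank $1$ to Fan and Wan [FW, Theorem 1.1]. Both treat all CM curves and all primes. OpenAI has announced the result for all elliptic curves over $\mathbb Q$ [OA].

These theorems reduce statements like Karighattam's to a bound on a Selmer corank, which an odd class number supplies through 2-descent. Without such a hypothesis, the best results I know are these.

- Ordering integers $D$ by $|D|$, Bhargava, Elkies and Shnidman [BES], using work of Ruth, show that at least 23.2% of the $E_D$ have rank $0$ and at least 41.1% have 3-Selmer rank $1$. The average rank is at most $1.21$.
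- In each cubic twist family $E_{Dn^2}$, the results of Alpöge, Bhargava and Shnidman [ABS] give rank $0$ for at least $1/6$ of the curves and 2-Selmer rank $1$ for at least $5/12$. The average rank is at most $4/3$.
- Koymans and Smith [KS] found the distribution of 3-Selmer groups in cubic twist families. For $x^3+y^3=n$ this gives at least 31.95% of rank $0$ and, with the converse theorem, at least 47.92% of rank $1$.
- Smith [Sm] proved that 100% of the quadratic twists of a fixed curve have $2^\infty$-Selmer corank at most $1$. Each such family has density zero among the $E_D$.

### New results

Put $\rho^*(D)=\rho(D)$ if $\rho(D)\ge2$, and $\rho^*(D)=0$ otherwise.

**Theorem A.** *As $X\to\infty$, the mean of $\rho^*$ tends to $0$ in each of the following families. In particular, 100% of each family has $\rho\le1$.*

1. *All curves $E_D$, up to isomorphism, of conductor at most $X$.*
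2. *The curves $E_{Dn^2}$ with $1\le n\le X$, for any fixed $D$ such that neither $D$ nor $-3D$ is a square.*
3. *The curves $E_{an^2/b}$ with $a,b$ coprime and squarefree, $|a|,|b|\le X$ and $1\le n\le Y$, for any $Y=Y(X)$ with $\exp\sqrt{\log X}\le Y\le X$.*

Call $D\in\mathbb Q^\times$ *eligible* if it is a unit at $2$ and $3$ and $|D|\equiv5$ or $7\pmod9$. For such $D$ put
$$\epsilon(D)=\operatorname{sgn}(D)\prod_{v_p(D)\text{ odd}}\Big(\frac{-1}p\Big)\prod_{v_p(D)\equiv2,4\ (6)}\Big(\frac{-3}p\Big).$$
For Karighattam's $D=a/b$ this equals $(-1)^{(a-b)/2}$.

**Theorem B.** *For 100% of the eligible $D$ in each set below, $E_{\epsilon(D)D}$ has algebraic and analytic rank $1$, and $E_{-\epsilon(D)D}$ has algebraic and analytic rank $0$.*

1. *The sixth-power-free integers $D$, ordered by the conductor of $E_D$.*
2. *The numbers $an^2/b$, ordered by $n$, for any fixed eligible $a/b$ with $a,b$ coprime and squarefree, whatever the class number.*
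3. *The numbers $an^2/b$ of family 3.*

**Theorem C.** *In families 1 and 2, and among all CM elliptic curves over $\mathbb Q$ ordered by conductor, 50% of the curves have algebraic and analytic rank $0$, and 50% have algebraic and analytic rank $1$. The Tate–Shafarevich group is finite for 100% of them, and the average algebraic rank is $1/2$.*

Theorem A uses no converse theorem. In Theorems B and C, the rank one assertions, and what follows from them, use the preprint [FW]. These are density statements: they do not decide an individual $D$ or exhibit a point. I do not treat the ordering by $|D|$, the case $Y=1$ of family 3, or the two square classes excluded in family 2.

### Method

On a grid of twists we describe the Selmer groups by one matrix over a group ring. Its $j$-fold differences are Frobenius symbols in Heisenberg-type fields, whose degree stays bounded even when the matrix is large. A Chebotarev theorem of Lemke Oliver and Smith [LS] then gives cancellation.

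Grids and iterated differences are Smith's idea [Sm]. First differences of Cassels–Tate pairings appear in [Mo] and [KS]. The matrix built from Kolyvagin primes follows [BD] and [MR], and the term "silent prime" is from [MR]. The passage from first moments of large Selmer groups to a 100% statement is as in [BSZ, Theorem 27].

## 2. Primes in fields of bounded degree

Fix $N\ge1$, and put $r=2N$ and $d=24\cdot3^{r+2^r}$. Let $X$ be large in terms of $N$. Implied constants and the constants $c>0$ depend only on $N$. For $0\le i\le r$ put
$$Z=(\log\log X)^2,\qquad\vartheta_i=10^{i-r-1},\qquad U_i=\exp\big((\log X)^{\vartheta_i}\big),\qquad U_i'=\exp\big((\log X)^{2\vartheta_i}\big).$$
A quantity is *negligible* if it is $O(\exp(-(\log X)^c))$. It remains so after taking a fixed root or multiplying by $e^{O(Z)}$.

Let $\nu(m)$ be the number of primes dividing $m$, and let $r_3(m)$ be the 3-rank of the class group of $\mathbb Q(\sqrt m)$. For a Galois field $K$ of degree at most $d$, let $m_K$ be the product of its ramified primes. Then $|\operatorname{disc}K|\ll m_K^d$.

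We use [LS, §1.2] with their parameter equal to $1/(20d)$. It gives a set of Galois fields of degree at most $d$, called *bad*, with two properties.

- The number of bad $K$ with $|\operatorname{disc}K|\le M$ is at most $M^{1/(20d)+o(1)}$. Hence $O(M^{1/10})$ bad fields have $m_K\le M$.
- If $K\ne\mathbb Q$ is Galois of degree at most $d$ and not bad, and $\chi$ is a faithful irreducible character of its group, then $\sum_{p\le H}\chi(\mathrm{Frob}_p)\ll He^{-c\sqrt{\log H}}$ for all $H\ge(\log|\operatorname{disc}K|)^{2+10d^2}$.

Call a nonzero integer $m$ *clean* if $|m|\le X^6$, $\nu(m)\le Z$, and $\gcd(m,m_K)\le m_K^{1/4}$ for every bad $K$ with $m_K>\log X$. Divisors of clean integers are clean. Failures of the gcd condition will be controlled by
$$\sum_{\substack{K\text{ bad}\\ m_K>\log X}}\ \sum_{\substack{g\mid m_K\\ g>m_K^{1/4}}}\frac{4^{\nu(g)}}g\ll\sum_{\substack{K\text{ bad}\\ m_K>\log X}}m_K^{-1/5}\ll(\log X)^{-1/10}.\tag{1}$$

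**Lemma 1.** *Let $D,n_0$ be clean, let $U_0\le H\le X$, and let $u\ge1$ be an integer with $\log u\le(\log H)^{1/3}$. Let $\chi\neq1$ be an irreducible character of $G_\mathbb Q$ whose kernel field $K$ has degree at most $d$ and is unramified outside $6Dn_0u$. If $u=1$ or $\chi(1)>1$, then $H^{-1}\sum_{p\le H}\chi(\mathrm{Frob}_p)$ is negligible.*

*Proof.* If $K$ is not bad, apply [LS], since $\log|\operatorname{disc}K|\ll\log X$.

If $K$ is bad, then $m_K\le\log X$ or $m_K\le6u\,m_K^{1/2}$. So $m_K\le\max(\log X,36u^2)$. For linear $\chi$ we have $u=1$, and the Siegel–Walfisz theorem applies.

For $\chi(1)>1$, note that $\log|\operatorname{disc}K|\ll(\log H)^{1/3}$. The effective Chebotarev theorem [LO] applies once $\log H\ge10d(\log|\operatorname{disc}K|)^2$. It evaluates the sum as
$$-\operatorname{ord}_{s=\beta}L(s,\chi)\cdot\mathrm{Li}(H^\beta)+O(He^{-c\sqrt{\log H}}),$$
where $\beta$ is the possible exceptional zero of $\zeta_K$. This zero is simple, so by Stark [St, Theorem 3] the order vanishes for every nonlinear irreducible $\chi$. ∎

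## 3. A matrix for the Selmer groups

Let $\omega=e^{2\pi i/3}$ and $k=\mathbb Q(\omega)$. Let $\psi$ be the quadratic character of $k$, and $\mathfrak c$ complex conjugation. We identify $\mu_3$ with $\mathbb F_3(\psi)$ using $\omega$, and $\frac13\mathbb Z/\mathbb Z$ with $\mathbb F_3$. From now on $\pi=\omega^2-\omega$, so that
$$\pi^2=-3,\qquad\mathfrak c\pi=-\pi,\qquad\omega^a\equiv1+a\pi\pmod{\pi^2}.$$
Put $A=\mathbb Z[\omega]/\pi^{2N+1}$, a self-injective ring. A bar denotes reduction modulo $\pi$.

Let $m$ be a nonzero integer, and let $\omega$ act on $E_m$ by $(x,y)\mapsto(\omega x,y)$. Then $E_m[\pi]=\{O,(0,\pm\sqrt m)\}$. Since $E_m$ is isogenous to its twist by $-3$, the $\mathbb Z_3[\omega]$-corank of $\mathrm{Sel}_{3^\infty}(E_m/k)$ is $\rho(m)$.

The group $\mathrm{Sel}_\pi(E_m/k)$ embeds in the group of cubic characters of $k(\sqrt m)$ unramified outside $6m$. Class field theory and Scholz's inequality $r_3(-3m)\le r_3(m)+1$ give
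$$\rho(m)\le\dim\mathrm{Sel}_\pi(E_m/k)\ll\nu(6m)+r_3(m)\ll\log(2|m|).\tag{2}$$

### Cells

Let $D_0$ be an integer such that neither $D_0$ nor $-3D_0$ is a square. Let $S$ be the set of primes dividing $6D_0$, and $\eta$ the character of $\mathbb Q(\sqrt{D_0})$. Put $\eta_+=\eta$ and $\eta_-=\eta\psi$. Call a prime $q$ *silent* for $D_0$ if $q\equiv1\pmod3$ and $(D_0/q)=-1$.

A *cell* is a product $C=C_1\times\dots\times C_r$ of disjoint nonempty finite sets of silent primes, such that $q'/q$ is a cube in $\mathbb Q_p$ whenever $p\in S$ and $q,q'\in C_i$. Fix a cell and put $Q=\bigcup C_i$.

For $\mathbf q\in C$ let $E_{\mathbf q}=E_{D_0(q_1\cdots q_r)^2}$, with corank $\rho_{\mathbf q}$. Fix $\mathbf q^0\in C$ and put
$$E=E_{\mathbf q^0},\qquad T=E[\pi^{2N+1}],\qquad V=\mathrm{Sel}_\pi(E/k),\qquad s=\dim_{\mathbb F_3}V.$$
Choose a generator to identify $T$ with $A$. Multiplication by $3^N$ identifies $T/\pi T$ with $E[\pi]=\mathbb F_3(\eta)$.

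Let $\Xi$ be the group generated by the ratios $q'/q$ with $q,q'$ in the same $C_i$. For $x\in\Xi$ take the real cube root, and define a cocycle $\kappa_x:G_\mathbb Q\to\mathbb F_3(\psi)$ by $\sigma(x^{1/3})=\omega^{-\kappa_x(\sigma)}x^{1/3}$. Put $\Omega=k(\Xi^{1/3})$ and $\Delta=\mathrm{Gal}(\Omega/k)$.

Suppose $p\in S$ or $p\equiv2\pmod3$. Every $x\in\Xi$ is then a cube in $\mathbb Q_p$. So a decomposition group at $p$ in $\Delta\rtimes\langle\mathfrak c\rangle$ has order at most $2$, and is conjugate into $\langle\mathfrak c\rangle$. We choose the decomposition group $G_p\subset G_\mathbb Q$ accordingly, so that
$$\kappa_x|_{G_p}=0\quad\text{for all }x\in\Xi.\tag{3}$$

We need three local facts.

**(L1)** At a silent prime $q$, a finite $G_q$-module whose composition factors are all $\mathbb F_3(\eta)$ has no cohomology. Indeed $H^0=0$, local duality gives $H^2=0$, and the Euler characteristic gives $H^1=0$.

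**(L2)** The Kummer image in $H^1(k_v,E[\pi])$ is isotropic for the cup product $\mathbb F_3(\eta)\times\mathbb F_3(\eta)\to\mu_3$. This is local Tate duality for the isogeny $\pi$, whose dual is $-\pi$.

**(L3)** Let $\ell\notin S$ be a prime with $\ell\equiv-1\pmod{3^{N+1}}$, and let $\phi\in G_\ell$ be a Frobenius element. Since $a_\ell(E)=0$, we have $\phi^2=-\ell=1$ on $T$. So $G_{k_\ell}$ acts trivially on $T$ and on $\Omega$. Its maximal abelian quotient of exponent $3^{N+1}$ is free over $\mathbb Z/3^{N+1}$ on $\phi^2$ and a tame inertia generator $\tau$. After replacing $\tau$ by $\tau^{-1}$ if necessary,
$$\operatorname{inv}_{k_\ell}(f\cup g)=f(\tau)g(\phi^2)-f(\phi^2)g(\tau)\qquad\text{for }f,g\in H^1(k_\ell,\mathbb F_3).$$

An *auxiliary set* is a set $L=\{\ell_1,\dots,\ell_s\}$ of primes as in (L3), with elements $\phi_b,\tau_b$, such that $\alpha\mapsto(\alpha(\phi_b^2))_b$ is a bijection $V\to\mathbb F_3^s$. We construct one in §5, and fix it for now. Put $L_\pm=\{b:\eta(\phi_b)=\pm1\}$.

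### The matrix

Let $B$ be a finite $A[\Delta]$-module. Define $\mathcal S(B)\subset H^1(k,T\otimes_AB)$ to consist of the classes $z$ such that:

- $z$ is unramified outside $S\cup L\cup Q$;
- for every place $v$ above $S$ and every $A$-linear $f:B\to A$, the class $(1\otimes f)z_v\in H^1(k_v,T)$ vanishes in $H^1(k_v,E)$.

The second condition makes sense because $G_{k_v}$ acts trivially on $B$. It is functorial and additive in $B$. For $B\cong A/\pi^i$ it is the Kummer condition on $E[\pi^i]$. Since $A$ is self-injective, the condition for a submodule of $B$ is the preimage of the condition for $B$.

**Lemma 2.** *We have $\mathcal S(\mathbb F_3)=V$. For every $B$, the map $\mathrm{ev}:z\mapsto(z(\phi_b^2))_b$ is a bijection $\mathcal S(B)\to B^s$.*

*Proof.* Clearly $V\subset\mathcal S(\mathbb F_3)$. For $z\in\mathcal S(\mathbb F_3)$ and $\beta\in V$, global reciprocity and (L1)–(L3) give $\sum_bz(\tau_b)\beta(\phi_b^2)=0$. As $\beta$ is arbitrary, $z$ is unramified at $L$. Hence $z\in V$.

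For injectivity, induct on the length of $B$, using an exact sequence $0\to\mathbb F_3\to B\to B''\to0$. A class $z$ with $\mathrm{ev}(z)=0$ vanishes in $\mathcal S(B'')$. It therefore comes from a class $z'\in H^1(k,E[\pi])$. By the remark on submodules, $z'\in\mathcal S(\mathbb F_3)=V$. Also $\mathrm{ev}(z')=0$, so $z'=0$.

For surjectivity, note that $T\otimes B$ and its Cartier dual have no $G_k$-invariants. The Greenberg–Wiles formula therefore gives
$$\#\mathcal S(B)\ge\prod_v\frac{\#\mathcal L_v}{\#H^0(k_v,T\otimes B)},$$
where $\mathcal L_v$ is the local condition. The ratio $\#(E(k_v)/\pi^i)/\#E(k_v)[\pi^i]$ is $3^i$ for $v\mid3$, and $1$ for other finite $v$. Splitting $B$ into cyclic $A$-modules, we find that the factor is $\#B$ at $v\mid 3$. It is $1/\#B$ at infinity, $\#B$ at each $\ell_b$, and $1$ elsewhere. So $\#\mathcal S(B)\ge(\#B)^s$. ∎

Apply Lemma 2 to $B=A[\Delta]$, and use functoriality for the maps $A[\Delta]\to B$. We obtain one matrix $\mathbf M\in\mathrm{Mat}_s(A[\Delta])$ such that
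$$(z(\tau_b))_b=\mathbf M\,\mathrm{ev}(z)\qquad\text{for all }B\text{ and all }z\in\mathcal S(B).\tag{4}$$
When the action on $T\otimes B$ extends to $G_\mathbb Q$, we may compute $\mathfrak cz$ by conjugating with $\phi_b$. This gives
$$(\mathfrak cz)(\phi_b^2)=\phi_b\,z(\phi_b^2).\tag{5}$$

For $\mathbf q\in C$ put $x=\prod q_i/q_i^0$. Let $M_{\mathbf q}\in\mathrm{Mat}_s(A)$ be the image of $\mathbf M$ under $\delta\mapsto\omega^{\kappa_x(\delta)}$. Since $\mathcal S(\mathbb F_3)=V$, we have $M_{\mathbf q}\equiv0\pmod\pi$.

**Lemma 3.** *There is a set $\mathcal V\subset A^s$ of at most $2\cdot3^{Ns}$ vectors $v$, each with $\bar v$ nonzero and supported on $L_+$ or on $L_-$, such that for all $\mathbf q\in C$,*
$$3^{N\rho_{\mathbf q}}\le1+\tfrac32\,\#\{v\in\mathcal V:M_{\mathbf q}v=0\}.$$

*Proof.* Let $F$ be any free $A$-module of rank $t$ with a semilinear involution. Each eigenspace of $F/3^NF$ has order $3^{Nt}$. Indeed, there are $2N$ graded pieces $\pi^iF/\pi^{i+1}F$, and multiplication by $\pi$ exchanges the two signs.

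Let $\mathfrak c$ act on $A^s=T^s$ by $(\phi_b)_b$. Let $\mathcal V$ consist of one lift of each eigenvector in $A^s/3^N$ that is nonzero modulo $\pi$. The claims about size and support follow.

The isomorphism $E_{\mathbf q}\to E$ that scales the coordinates by $x^{-2/3}$ and $x^{-1}$ identifies $E_{\mathbf q}[\pi^{2N+1}]$ with $T\otimes A(\omega^{\kappa_x})$. It is defined over $k_v$ for $v$ above $S$, and commutes with each $\phi_b$ by (3). By (4) and (5), $\mathrm{ev}$ embeds $\mathrm{Sel}_{\pi^{2N+1}}(E_{\mathbf q}/k)$ in $\ker M_{\mathbf q}$, compatibly with $\mathfrak c$.

Since $E_{\mathbf q}(k)[\pi]=0$, this Selmer group is the $\pi^{2N+1}$-torsion of $\mathrm{Sel}_{3^\infty}(E_{\mathbf q}/k)$. The divisible part contributes a $\mathfrak c$-stable free submodule $F\subset\ker M_{\mathbf q}$ of rank $\rho_{\mathbf q}$. It is a direct summand of $A^s$, because $A$ is self-injective.

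If $\rho_{\mathbf q}\ge1$, some eigenspace of $F/3^NF$ has nonzero image modulo $\pi$. At least $\frac23\,3^{N\rho_{\mathbf q}}$ of its elements are then nonzero modulo $\pi$. Their lifts in $\mathcal V$ lie in $\ker M_{\mathbf q}$, because $3^NM_{\mathbf q}=0$. ∎

## 4. Differences of the matrix are Frobenius symbols

Given $q_i,q_i'\in C_i$ and a function on $C$, let $\partial_i$ denote its value at $q_i'$ minus its value at $q_i$, with the other coordinates fixed.

**Proposition 4.** *Let $1\le j\le r$, let $e$ be a sign, and put $e'=(-1)^{j-1}e$. Let $v,w\in A^s$ have linearly independent reductions, supported on $L_e$ and $L_{e'}$ respectively. Fix $q_i\ne q_i'$ in $C_i$ for $i<j$, and put $\Sigma=S\cup L\cup\{q_i,q_i':i<j\}$.*

*Then there are a Galois field $K$ of degree at most $d/6$, unramified outside $\Sigma$, and a class function $f$ on $\mathrm{Gal}(K/\mathbb Q)$ with the following properties.*

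- *We have $|f|\le1$, and $f$ is orthogonal to all linear characters.*
- *For all $q_j\ne q_j'$ in $C_j$ and all values of the remaining coordinates,*
$$\partial_1\cdots\partial_j\,(w\cdot M_{\mathbf q}v)\equiv\pi^j\Phi\pmod{\pi^{j+1}},\qquad\text{where }\ \omega^\Phi=f(\mathrm{Frob}_{q_j'})\,\overline{f(\mathrm{Frob}_{q_j})}.$$
*In the last expression the bar is complex conjugation.*

*Proof.* **Step 1: the difference.** Put $\kappa_i=\kappa_{q_i'/q_i}$, and write $w\cdot\mathbf Mv=\sum_{\delta\in\Delta}m_\delta\delta$. The difference equals
$$\sum_\delta m_\delta\,\omega^{\kappa_x(\delta)}\prod_{i\le j}(\omega^{\kappa_i(\delta)}-1).$$
Modulo $\pi^{j+1}$ this is $\pi^j\Phi$, where
$$\Phi=\sum_\delta\bar m_\delta\prod_{i\le j}\kappa_i(\delta)\in\mathbb F_3.\tag{6}$$

**Step 2: three cocycles.** Let $R=\mathbb F_3[t_1,\dots,t_{j-1}]/(t_1^2,\dots,t_{j-1}^2)$ and $\tilde R=R[t_j]/(t_j^2)$. Let $G_\mathbb Q$ act on these rings by $\sigma(t_i)=\psi(\sigma)t_i$. Then $\theta=\prod_{i<j}(1+\kappa_it_i)$ is a multiplicative cocycle. Define three $G_\mathbb Q$-modules, on which $\sigma$ acts as follows:
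$$\begin{aligned}P=R:&\quad a\mapsto\eta_e(\sigma)\,\theta(\sigma)\,\sigma(a),\\ P'=R:&\quad a\mapsto\eta_{e'}(\sigma)\,\theta(\sigma)^{-1}\sigma(a),\\ \tilde P=\tilde R:&\quad a\mapsto\eta_e(\sigma)\,\theta(\sigma)(1+\kappa_j(\sigma)t_j)\,\sigma(a).\end{aligned}$$
Let $\langle a,a'\rangle$ be the coefficient of $t_1\cdots t_{j-1}$ in $aa'$. This pairing $P\times P'\to\mathbb F_3$ is $G_\mathbb Q$-invariant, because $\eta_e\eta_{e'}\psi^{j-1}=1$. We use it to form cup products.

Over $k$, each module has the form $T\otimes B=E[\pi]\otimes_{\mathbb F_3}B$. The local condition above $S$ says that every coordinate lies in the Kummer image. It is therefore preserved by $\mathfrak c$.

By Lemma 2 there are unique classes in the three groups $\mathcal S(B)$ with $\mathrm{ev}$ equal to $\bar v$, $\bar w$ and $\bar v$ respectively. By (3), (5) and the support hypothesis, they are fixed by $\mathfrak c$. So they come from cocycles on $G_\mathbb Q$:
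$$z\in Z^1(P),\qquad y\in Z^1(P'),\qquad\tilde z\in Z^1(\tilde P).$$
The cocycles $z$ and $y$ do not depend on $q_j,q_j'$. By (L1), they factor through the Galois group $G_\Sigma$ of the maximal extension unramified outside $\Sigma\cup\{\infty\}$. Likewise, $\tilde z$ is unramified outside $\Sigma\cup\{q_j,q_j'\}$.

By uniqueness, $\tilde z$ reduces modulo $t_j$ to the class of $z$. After adding a coboundary, we may write $\tilde z=z+z_1t_j$, where $z_1$ is a cochain with values in $P\otimes\mu_3$. The cocycle condition, together with (4) and (6), gives
$$dz_1=-\kappa_j\cup z,\qquad z_1(\phi_b^2)=0,\qquad\Phi=\sum_b\langle z_1(\tau_b),y(\phi_b^2)\rangle.\tag{7}$$

**Step 3: $z\cup y$ is a coboundary.** This class is locally trivial at every $p\in\Sigma$. For $p\not\equiv1\pmod3$ we have $H^2(\mathbb Q_p,\mathbb F_3)=0$. At the other primes of $S$ use (L2), and at the silent primes use (L1).

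By Poitou–Tate duality, the group of locally trivial classes in $H^2(G_\Sigma,\mathbb F_3)$ is dual to the group of locally trivial classes in $H^1(G_\Sigma,\mu_3)$. The latter is zero, since a rational $\Sigma$-unit that is a cube at every $p\in\Sigma$ is a cube. So $z\cup y=d\gamma$ for a continuous $\gamma:G_\Sigma\to\mathbb F_3$. Explicitly,
$$\gamma(gh)=\gamma(g)+\gamma(h)-\langle z(g),g\,y(h)\rangle.\tag{8}$$

At a prime $q\in Q$, (L1) gives a unique $a_q\in P$ with $z|_{G_q}=da_q$. Then $\gamma_q=\gamma-a_q\cup y$ is a homomorphism $G_q\to\mathbb F_3$. It is unramified if $q\notin\Sigma$. Add to $\gamma$ suitable cubic characters of conductors $q_i,q_i'$ for $i<j$; these exist because the primes are $1$ modulo $3$. We may then assume that $\gamma_q$ is unramified for all $q\in Q$.

If $\psi(\sigma)=1$ and $\eta(\sigma)=-1$, then $\sigma-1$ is invertible on $P$. For such $\sigma$ put
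$$\Gamma(\sigma)=\gamma(\sigma)-\langle(\sigma-1)^{-1}z(\sigma),\,y(\sigma)\rangle.$$
Thus $\gamma_q(\sigma)=\Gamma(\sigma)$ for a Frobenius element $\sigma\in G_q$.

**Step 4: reciprocity.** By (7), the cochain $\xi=z_1\cup y-\kappa_j\cup\gamma$ is a 2-cocycle with values in $\mu_3$. We compute its local invariants.

- At $p\in S$, we have $\kappa_j=0$ by (3). Over $k_v$, the class $z_1\cup y$ is a sum of cup products of Kummer classes. The invariant is $0$ by (L2).
- At $\ell_b$, again $\kappa_j=0$. By (L3) and (7), the invariants over the fields $k_{\ell_b}$ sum to $\Phi$. Those over the fields $\mathbb Q_{\ell_b}$ therefore sum to $\Phi/2=-\Phi$.
- At $q\in Q$, (L1) gives $\tilde z=d(a_q+a't_j)$ for some $a'$. So $z_1=da'+\kappa_j\cup a_q$, and $\xi$ is cohomologous to $-\kappa_j\cup\gamma_q$. Since $\gamma_q$ is unramified, the invariant is $\pm v_q(q_j'/q_j)\,\gamma_q(\mathrm{Frob}_q)$, with a sign independent of $q$.
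- At every other finite prime $\xi$ is unramified, so the invariant is $0$. It is also $0$ at infinity.

The invariants sum to zero. Hence
$$\Phi=\pm\big(\Gamma(\sigma')-\Gamma(\sigma)\big)\tag{9}$$
for all Frobenius elements $\sigma$ at $q_j$ and $\sigma'$ at $q_j'$.

**Step 5: the symbol is nonabelian.** Let $\mathcal N$ be the normal subgroup on which $\eta=\psi=1$ and $\kappa_i=0$ for all $i<j$. It has index $4\cdot3^{j-1}$, because the primes $q_i,q_i'$ are distinct. The map $(z,y):\mathcal N\to P\oplus P'$ is a homomorphism with $G_\mathbb Q$-stable image. We claim that it is onto.

The reductions of $z$ and $y$ modulo $(t_1,\dots,t_{j-1})$ are independent in $V$, since $\bar v$ and $\bar w$ are independent. The group $G_k/\mathcal N$ is abelian and acts nontrivially on $\mathbb F_3(\eta)$, so $H^1(G_k/\mathcal N,\mathbb F_3(\eta))=0$. The two reductions therefore map $\mathcal N$ onto $\mathbb F_3^2$. This quotient is the module of coinvariants of $P\oplus P'$ for the 3-group $G_{k(\sqrt{D_0})}/\mathcal N$. Nakayama's lemma proves the claim.

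Let $\mathcal N_1$ be the kernel of $(z,y)$ on $\mathcal N$. By (8),
$$\gamma(gh)=\gamma(hg)=\gamma(g)+\gamma(h)\qquad(g\in G_\mathbb Q,\ h\in\mathcal N_1).$$
So $\gamma|_{\mathcal N_1}$ is a conjugation-invariant homomorphism. Its kernel cuts out a Galois field $K$ unramified outside $\Sigma$, of degree at most $4\cdot3^{j+2^j}\le d/6$. The image of $\mathcal N_1$ in $\mathrm{Gal}(K/\mathbb Q)$ is central.

Choose $g,h\in\mathcal N$ with images $(t_1\cdots t_{j-1},0)$ and $(0,1)$. By (8), $\gamma(hg)-\gamma(gh)=1$. So the commutator $\zeta=h^{-1}g^{-1}hg\in\mathcal N_1$ has $\gamma(\zeta)=1$. It follows that $\Gamma(\sigma\zeta)=\Gamma(\sigma)+1$.

Extend $\omega^{\pm\Gamma}$ by zero to a function on $\mathrm{Gal}(K/\mathbb Q)$, with the sign from (9). Let $f$ be its average over conjugates. Since (9) holds for all choices of Frobenius elements, the formula for $\omega^\Phi$ follows. Finally, $f(\sigma\zeta)=\omega^{\pm1}f(\sigma)$, while every linear character is trivial on $\zeta$. So $f$ is orthogonal to the linear characters. ∎

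## 5. A moment bound on grids

Call an integer $D$ *admissible* if it is clean, $r_3(D)\le Z$, and neither $D$ nor $-3D$ is a square.

**Proposition 5.** *Let $D$ be admissible, let $n_0$ be clean, and put $D_0=Dn_0^2$. For $1\le i\le r$ let $U_i\le H_i\le U_i'$, and let $Q_i$ be the set of primes in $(H_i,(1+1/r)H_i]$ that are silent for $D_0$. Then*
$$\mathbb E_{\mathbf q\in Q_1\times\dots\times Q_r}\ 3^{N\rho_{\mathbf q}}\le5\cdot3^N.$$

*Proof.* Lemma 1 gives $\#Q_i\asymp H_i/\log H_i$. Partition each $Q_i$ according to the image in $\prod_{p\in S}\mathbb Z_p^\times/\mathbb Z_p^{\times3}$. This partitions the grid into at most $3^{r\#S}=e^{O(Z)}$ cells. Fix a cell $C$, and let $\mu(C)$ be its proportion of the grid. By (2), $s\ll Z$.

**An auxiliary set.** We choose primes $\ell\le U_0$ one at a time. The kernel in $V$ of localization at the primes already chosen is $\mathfrak c$-stable. If it is nonzero, it contains an eigenvector $\alpha\ne0$, of sign $e$ say.

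Then $\alpha$ comes from $H^1(\mathbb Q,\mathbb F_3(\eta_e))$, and cuts out an $S_3$-field unramified outside $S$. Its quadratic subfield is not $k$, so it is linearly disjoint from $\mathbb Q(\mu_{3^{N+1}})$. Apply Lemma 1 with $u=1$ to the characters of the compositum. We get a prime $\ell\le U_0$ outside $S$, with $\ell\equiv-1\pmod{3^{N+1}}$, whose Frobenius in $S_3$ is a 3-cycle.

For this prime $\alpha(\phi^2)\ne0$, so the dimension of the kernel drops by one. After $s$ steps we have an auxiliary set.

**Detecting $M_{\mathbf q}v=0$.** Fix $v\in\mathcal V$ with $\bar v$ supported on $L_e$, and fix $b_0$ with $\bar v_{b_0}\ne0$. Let $\mathcal T\subset A^s$ be the additive group of vectors $w$ satisfying
$$w_{b_0}=0,\qquad w_b\in\mathbb Z\cdot\pi\ \ (b\in L_e),\qquad w_b\in\mathbb Z\cdot1\ \ (b\in L_{-e}).$$
The subgroup $\mathcal T_0=\mathcal T\cap\pi^{2N}A^s$ has index $3^{N(s-1)}$. Choose an additive character $\lambda$ of $A$ with $\lambda(\pi^{2N})=\omega$. Then
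$$1_{M_{\mathbf q}v=0}\le\mathbb E_{w\in\mathcal T}\ \lambda(w\cdot M_{\mathbf q}v),\tag{10}$$
since the right side is $0$ or $1$, and equals $1$ when $M_{\mathbf q}v=0$.

**Cancellation.** We claim that for $w\in\mathcal T\setminus\mathcal T_0$, the function $\Psi(\mathbf q)=1_C(\mathbf q)\lambda(w\cdot M_{\mathbf q}v)$ has negligible mean on the grid.

Write $w=\pi^{2N-j}w'$ with $1\le j\le r$ and $\bar w'\ne0$. Nonzero coordinates of $w$ have odd $\pi$-adic valuation on $L_e$ and even valuation on $L_{-e}$. So $\bar w'$ is supported on $L_e$ if $j$ is odd, and on $L_{-e}$ if $j$ is even. It is independent of $\bar v$, because $\bar w'_{b_0}=0$. Hence Proposition 4 applies to $v$ and $w'$.

Fix $q_{j+1},\dots,q_r$. Apply Cauchy–Schwarz once in each of the first $j$ variables. This bounds $|\mathbb E_{q_1,\dots,q_j}\Psi|^{2^j}$ by the mean, over $q_i,q_i'\in Q_i$ for $i\le j$, of the product of $\Psi$ at the $2^j$ vertices, with alternate vertices conjugated. The product is $\omega^\Phi$ if all vertices lie in $C$, and $0$ otherwise.

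Terms with some $q_i=q_i'$ contribute a negligible amount. For fixed $q_i\ne q_i'$ in $C_i$ with $i<j$, Proposition 4 shows that the mean over $q_j,q_j'$ is
$$\Big|\mathbb E_{q\in Q_j}1_{C_j}(q)f(\mathrm{Frob}_q)\Big|^2+O(1/\#Q_j).\tag{11}$$

On the primes of the $j$-th interval outside $S$, the function $1_{C_j}$ is a linear combination of Dirichlet characters of order dividing $6$, unramified outside $S$. The absolute values of the coefficients sum to at most $1$. The function $f$ is a combination of $O(1)$ nonlinear irreducible characters, with bounded coefficients.

Each product of two such characters is irreducible and nonlinear. Its kernel field has degree at most $d$ and is unramified outside $6Dn_0u$, where $u=\prod_b\ell_b\prod_{i<j}q_iq_i'$. Moreover,
$$\log u\ll(\log X)^{2\vartheta_{j-1}}=o\big((\log H_j)^{1/3}\big).$$
So Lemma 1 shows that (11) is negligible. This proves the claim.

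**Conclusion.** Use the trivial bound for $w\in\mathcal T_0$ in (10). By Lemma 3,
$$\mathbb E\big[1_C\,3^{N\rho_{\mathbf q}}\big]\le\mu(C)+3\cdot3^{Ns}\big(3^{-N(s-1)}\mu(C)+\text{negligible}\big).$$
Since $3^{Ns}=e^{O(Z)}$, this is $(1+3^{N+1})\mu(C)$ plus a negligible quantity. Summing over the $e^{O(Z)}$ cells proves the proposition. ∎

## 6. From grids to integers

**Theorem 6.** *Let $X$ be large in terms of $N$. For every admissible $D$ and every $Y$ with $\exp\sqrt{\log X}\le Y\le X$,*
$$\sum_{n\le Y}\rho^*(Dn^2)\le111\cdot3^{-N}Y.$$

*Proof.* For $1\le i\le r$, cover $(U_i,U_i']$ by consecutive intervals $(H,(1+1/r)H]$ with $U_i\le H\le U_i'$. Let $\mathcal P_i$ be the set of primes in their union that are silent for $D$. These sets are disjoint and lie below $Y$. By Lemma 1,
$$\Lambda_i:=\sum_{q\in\mathcal P_i}1/q\gg\log\log X.$$
Let $\nu_i(n)$ count the primes of $\mathcal P_i$ dividing $n$, and put $t=1-1/r$. Call $n\le Y$ *regular* if it is clean, has $\nu_i(n)\ge t\Lambda_i$ for all $i$, and is not divisible by the square of a prime exceeding $U_1$.

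**Irregular $n$.** The number of $n\le Y$ with $\nu(n)>Z$ is $O(2^{-Z}Y\log X)$. By (2), they contribute $o(Y)$ to the sum. All other $n$ have $\rho(Dn^2)\ll Z$.

By (1), the gcd condition fails for $O(Y(\log X)^{-1/10})$ integers. The condition on squares fails for $O(Y/U_1)$ integers. The standard upper bound for multiplicative functions [HT, Theorem 01] gives $\sum_{n\le Y}t^{\nu_i(n)}\ll Ye^{(t-1)\Lambda_i}$. Hence
$$\#\{n\le Y:\nu_i(n)<t\Lambda_i\}\ll Ye^{(t-1-t\log t)\Lambda_i}\ll Y(\log X)^{-c}.$$
So the irregular $n$ contribute $o(Y)$, uniformly in $D$.

**Regular $n$.** A regular $n$ has at least $t^r\prod\Lambda_i\ge\frac14\prod\Lambda_i$ representations $n=n_0q_1\cdots q_r$ with $q_i\in\mathcal P_i$. In each, $n_0$ is clean and the $q_i$ are silent for $Dn_0^2$.

If $q_i$ lies in the interval $J_i$ with left endpoint $H_i$, then $n_0\le Y/\prod H_i$. Proposition 5 gives
$$\frac14\prod_i\Lambda_i\sum_{n\text{ regular}}3^{N\rho(Dn^2)}\le5\cdot3^N\,Y\sum_{J_1,\dots,J_r}\prod_i\frac{\#(\mathcal P_i\cap J_i)}{H_i}\le5\cdot3^N\,Y\Big(1+\frac1r\Big)^r\prod_i\Lambda_i.$$
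So the sum of $3^{N\rho(Dn^2)}$ over regular $n$ is at most $55\cdot3^NY$. The inequality $\rho^*\le2\cdot3^{N(\rho-2)}$ completes the proof. ∎

## 7. Proofs of Theorems A, B and C

### Conductors and root numbers

Let $D$ be a sixth-power-free integer, and let $\operatorname{rad}D$ be the product of its prime factors $p\ge5$. The conductor of $E_D$ is $(\operatorname{rad}D)^2$ times a bounded factor supported at $2$ and $3$.

By [VA, §4], the root number is $-W_2W_3\prod_{p\ge5}W_p$. For $p\ge5$, the factor $W_p$ is $(-1/p)$ if $v_p(D)$ is odd, $(-3/p)$ if $v_p(D)\in\{2,4\}$, and $1$ otherwise. If $D$ is prime to $6$, then $W_2=-1$, and $W_3=-1$ exactly when $D\equiv5,7\pmod9$.

Write $D=\pm2^i3^jD'$ with $D'>0$ prime to $6$. The sign, $i$, $j$ and $D'\bmod72$ determine $W_2$, $W_3$ and the bounded factor in the conductor.

Let $\chi$ be a character modulo $72$. Up to an Euler product that converges absolutely for $\operatorname{Re}s>1/2$, the series $\sum\chi(D')(\operatorname{rad}D')^{-s}$ equals $\prod_{i=1}^5L(s,\chi^i)$. Its pole at $s=1$ has order $5$ exactly when $\chi$ is principal. Inserting the factor $\prod_{p\ge5}W_p$ replaces the product by
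$$\prod_{i=1,3,5}L(s,\chi_{-4}\chi^i)\prod_{i=2,4}L(s,\chi_{-3}\chi^i).$$
The last two characters are odd, so this has a pole of order at most $3$.

By Perron's formula, each class of $D'$ modulo $72$ contains $\asymp X(\log X)^4$ values with $\operatorname{rad}D'\le X$, and their root numbers sum to $O(X(\log X)^2)$. So there are $\asymp X(\log X)^4$ curves $E_D$ of conductor at most $X^2$. Their root numbers are equidistributed, and a positive proportion of the $D$ are eligible.

### Proof of Theorem A

In each family we bound the limit superior of the mean by an absolute constant times $3^{-N}$. Since $N$ is arbitrary, this suffices.

**Family 2.** Scale $D$ by a sixth power to make it an integer. It is admissible for all large $X$, so Theorem 6 applies with $Y=X$.

For the other two families we must discard inadmissible $D$. Call $D$ *large* if $\nu(D)>Z$ or $r_3(D)>Z$. For $|D|\le X^6$ and $1\le Y\le X$, (2) gives
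$$\sum_{n\le Y}\rho(Dn^2)\ll\begin{cases}Y\log X&\text{if }D\text{ is large},\\ YZ&\text{otherwise.}\end{cases}\tag{12}$$
Davenport and Heilbronn [DH] proved that $\sum_{|\mathfrak d|\le M}3^{r_3(\mathfrak d)}\ll M$, where $\mathfrak d$ runs over fundamental discriminants. Hence
$$\#\{|\mathfrak d|\le M:r_3(\mathfrak d)>Z\}\ll3^{-Z}M.\tag{13}$$

**Family 3.** Here $E_{an^2/b}\cong E_{Dn^2}$ with $D=ab^5$, and there are $\asymp X^2$ pairs $(a,b)$.

At most $O(2^{-Z}X^2\log^2X)$ pairs have $\nu(D)>Z$. Each field $\mathbb Q(\sqrt{\mathfrak d})$ arises from $O(2^{\nu(\mathfrak d)})$ pairs. By (13) and Cauchy–Schwarz, $O(3^{-Z/2}X^2\log^2X)$ pairs have $r_3(D)>Z$.

For squarefree $g$, the number of pairs with $g\mid ab$ is $O(2^{\nu(g)}X^2/g)$. By (1), the remaining inadmissible pairs number $O(X^2(\log X)^{-1/10})$. Now apply (12) to the inadmissible pairs and Theorem 6 to the rest.

**Family 1.** Consider conductors at most $X^2$. Write each sixth-power-free parameter as $Dn^2$, where $n$ is the product of the primes $p\ge5$ that occur with exponent $2$. Then $|D|\le X^6$ and $n\le Y_D:=X/\operatorname{rad}D$. We bound the sum over $n$ by the sum over all $n\le Y_D$.

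Give $D$ the weight $1/\operatorname{rad}D$. Each value $m$ of $\operatorname{rad}D$ arises from $72\cdot4^{\nu(m)}$ integers $D$. So the total weight is $O((\log X)^4)$, with an absolute constant. By Theorem 6, the admissible $D$ with $Y_D\ge\exp\sqrt{\log X}$ contribute $O(3^{-N}X(\log X)^4)$, again with an absolute constant.

The remaining $D$ have small weight.

- Those with $\nu(D)>Z$ have weight $O(2^{-Z}(\log X)^8)$.
- Those for which $\mathbb Q(\sqrt D)$ has a given discriminant $\mathfrak d$ have weight $O(3^{\nu(\mathfrak d)}|\mathfrak d|^{-1}\log X)$, and $|\mathfrak d|\le24X$. By (13), partial summation and Cauchy–Schwarz, those with $r_3(D)>Z$ have weight $O(3^{-Z/2}(\log X)^6)$.
- By the same bound, those with $D$ or $-3D$ a square have weight $O(\log X)$.
- Those divisible by a squarefree $g$ have weight $O(4^{\nu(g)}g^{-1}(\log X)^4)$. By (1), those failing the gcd condition have weight $O((\log X)^{3.9})$.
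- Those with $Y_D<\exp\sqrt{\log X}$ have $\operatorname{rad}D$ in $O(\sqrt{\log X})$ dyadic ranges. Since $\sum_{m\le M}4^{\nu(m)}\ll M(\log 2M)^3$, they have weight $O((\log X)^{3.5})$.

By (12), all these contribute $o(X(\log X)^4)$. Dividing by the number of curves completes the proof. ∎

### Proof of Theorem B

For eligible $D$, the formula above shows that $E_{\epsilon(D)D}$ has root number $-1$ and $E_{-\epsilon(D)D}$ has root number $+1$.

Eligible parameters have positive lower density in each of the three sets. For the first set this was shown above. For the others, take $a/b$ eligible and $n\equiv\pm1\pmod{18}$.

Theorem A applies to both $D$ and $-D$. In the first set, their conductors differ by a bounded factor. In the second, none of $\pm a/b$ and $\pm3a/b$ is a square. The third set is stable under negation.

So for 100% of eligible $D$, both coranks are at most $1$. By parity, $\rho(\epsilon(D)D)=1$ and $\rho(-\epsilon(D)D)=0$. The converse theorem finishes the proof. ∎

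### Proof of Theorem C

Root numbers are equidistributed in family 1 by the calculation above, and in family 2 by [ABS, §6]. By Theorem A and parity, $\rho=0$ and $\rho=1$ each have density $1/2$. The converse theorem gives the ranks and the finiteness of the Tate–Shafarevich group for these curves. The other curves have rank at most $\rho^*$, whose mean tends to $0$. So the average rank is $1/2$.

The remaining CM curves over $\mathbb Q$ form the quartic twist family with $j=1728$ and eleven quadratic twist families. Only $O(X(\log X)^2)$ of them have conductor at most $X^2$, and each has rank $O(\log X)$ by 2-descent. They affect neither the densities nor the average. ∎
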